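\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\cau}{\mathbf{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\Im}{\operatorname{Im}}
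\renewcommand{\Re}{\operatorname{Re}}

\title{Entropy of noisy eigenvectors and rigidity of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Hermitian matrices with independent noise on the diagonal and otherwise arbitrary entries. Our main result is an exact identity that expresses the Shannon entropy of the eigenvectors through the two-point function of the eigenvalues. It yields the relation $\chi+D=1$ between level compressibility and information dimension, conjectured by Bogomolny and Giraud for critical disordered systems. The relation turns out to hold scale by scale, whether or not the system is critical. The results apply to the Anderson model with Gaussian potential in every dimension, at every disorder strength and every energy, including a mobility edge. For this model we show that the local eigenvalue statistics are mixed Poisson if and only if neighboring eigenvectors have asymptotically disjoint supports. In every other case the levels repel, and if the eigenvectors fill the volume then the spectrum is incompressible. The proof replaces Dyson Brownian motion by a Cauchy jump process on the diagonal. Along this process, the quadratic variation of the empirical spectral density equals the Fisher information of the local spectral densities.
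\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the relation between the eigenvalues $\lambda_j$ and the normalized eigenvectors $u_j$ of an $N\times N$ matrix $H=B+V$. Here $V$ is diagonal with independent random entries and $B$ is Hermitian. We assume no local law for $B$, no geometric structure and no small parameter.

A guiding belief in the theory of disordered systems is that eigenvalue statistics and eigenvector statistics determine each other. Localized eigenvectors should come with Poisson eigenvalues. Extended eigenvectors should be Gaussian and should come with rigid, repelling eigenvalues. Each half of this picture has been confirmed in a large class of models. Poisson statistics were derived from exponential localization by Molchanov \cite{Mol} and Minami \cite{Min}. On the extended side, Bourgade and Yau \cite{BY} and Marcinek and Yau \cite{MY} proved that weak mean field noise makes eigenvectors Gaussian; see \cite{BL} for a quantitative version. The same noise produces Wigner--Dyson eigenvalue statistics \cite{LSY}. He, Huang and Wang \cite{HHW} recently deduced bulk universality for random regular graphs from Gaussian eigenvector moments, through the loop equations of Bourgade and Huang \cite{BH}. For the Anderson model itself, results on extended states at weak disorder have been announced in \cite{OAI,FVA}.

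These theorems begin by placing the model in one of the two phases. Much less is known at the transition between them. There the eigenvectors are expected to be multifractal, and the eigenvalues are expected to follow neither Poisson nor Wigner--Dyson statistics \cite{EM}. Two numbers summarize this behavior. The \emph{information dimension} $D$ and the \emph{level compressibility} $\chi$ are defined informally by
\begin{equation}\label{eq:informal}
-\sum_x|u_j(x)|^2\log|u_j(x)|^2\approx D\log N,
\qquad
\Var\#\{j:\lambda_j\in J\}\approx\chi\,\EE\#\{j:\lambda_j\in J\},
\end{equation}
where $J$ is a short interval containing many eigenvalues. One has $(D,\chi)=(0,1)$ in the localized phase and $(D,\chi)=(1,0)$ in the extended phase. Chalker, Kravtsov and Lerner \cite{CKL} proposed a formula for $\chi$ in terms of a different fractal dimension, which turned out to be accurate only near the extended phase \cite{EM}. Bogomolny and Giraud \cite{BG} then conjectured that every critical system satisfies
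\begin{equation}\label{eq:BG}
\chi+D=1 .
\end{equation}
The evidence consists of perturbative expansions and numerical experiments \cite{BG,JHKAV}. We are not aware of a general derivation, even a heuristic one.

We show that \eqref{eq:BG} comes from an identity that has nothing to do with criticality. Measure energy in units of $1/N$. Let $h(y)$ be the mean entropy of the weights $|u_j(x)|^2$ that a site $x$ gives to the eigenvalues in a Lorentzian window of width $y$. Let $\chi(y)$ be the variance of the eigenvalue count in the same window, divided by its value for a Poisson process. In the limit $N\to\infty$ we prove that
\begin{equation}\label{eq:intro_main}
\chi(y)+\frac{dh(y)}{d\log y}=1\qquad\text{for every }y>0 .
\end{equation}
Since $\chi(\cdot)$ determines the pair correlation function of the eigenvalues, so does the entropy of the eigenvectors, and conversely. We also prove a version of \eqref{eq:intro_main} summed over all scales. It gives the entropy of the whole eigenvector, as in \eqref{eq:informal}.

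The mechanism is short enough to describe here. Let $G(z)=(H-z)^{-1}$ with $z=E+\ii\eta$, and let the diagonal entries of $H$ perform independent Cauchy processes in a time variable $\gamma$. By Lloyd's formula \cite{Llo}, the drift of $G$ is $\partial_\eta G$. A jump of size $r$ at the site $x$ changes $\tr G$ by $-rG_{xx}'/(1+rG_{xx})$, and such jumps occur at rate $dr/(\pi r^2)$. The resulting quadratic variation can be computed exactly:
\begin{equation}\label{eq:intro_qv}
\int_\RR\left|\frac{rG_{xx}'}{1+rG_{xx}}\right|^2\frac{dr}{\pi r^2}
=\frac{|G_{xx}'|^2}{\Im G_{xx}}
=\Delta\big(\Im G_{xx}\log\Im G_{xx}\big),
\end{equation}
where $\Delta=\partial_E^2+\partial_\eta^2$. Therefore
\begin{equation}\label{eq:intro_pde}
(\partial_\gamma-\partial_\eta)\Var\tr G=\Delta\sum_x\EE\big[\Im G_{xx}\log\Im G_{xx}\big].
\end{equation}
The left side sees only eigenvalues, while the right side is an entropy of eigenvectors. When $\eta$ is small, the derivatives in $\gamma$ and $E$ are negligible next to those in $\eta$, because a small change of $\gamma$ or $E$ hardly changes the law of $H$. One integration in $\eta$ then gives \eqref{eq:intro_main}.

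The idea of comparing level statistics with wave functions by letting the potential evolve in a fictitious time is due to Chalker, Lerner and Smith \cite{CLS}. They used Brownian motion, which requires an uncontrolled decoupling of eigenvalues from eigenvectors. The Cauchy process removes the need for it. A related martingale interpolation of the Cauchy potential, by complex Brownian motions, is used by Sabot \cite{Sab} in a comparison with the $\mathbb H^{2|2}$ model. The only nonelementary input in our proofs is the eigenvalue counting bound of Combes, Germinet and Klein \cite{CGK}.

The following two models are the standard examples of an Anderson transition.

\begin{definition}[Anderson model]\label{def:anderson}
Let $B$ be the adjacency matrix of a box or torus in $\ZZ^d$ with $N$ sites, possibly with magnetic phases. Let the $V_x$ be independent and identically distributed.
\end{definition}

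\begin{definition}[Critical power-law band matrices \cite{MFDQS}]\label{def:prbm}
Fix $b>0$. Let the entries $H_{xy}$, $1\le x\le y\le N$, be independent centered Gaussians with variance $(1+|x-y|^2/b^2)^{-1}$.
\end{definition}

Identity \eqref{eq:intro_main} holds at every energy for the second model, and for the first when the potential is Gaussian or Cauchy. It has consequences in both phases as well. We obtain a necessary and sufficient condition on the eigenvectors for Poisson statistics, whose necessity is a converse to Minami's theorem. We also show that delocalization alone, with no Gaussianity, forces level repulsion and an incompressible spectrum.

We should say what is not proved. We do not show that the exponents in \eqref{eq:informal} exist in any given model, or that they take the same value on all scales. That is the scaling hypothesis, and our theorems relate the two sides without it. We do not identify the eigenvalue process in the extended phase. Finally, two situations require a vanishing amount of extra noise or of averaging: potentials with bounded support, and the sum over all scales. The precise amounts are given in Lemma \ref{lem:examples} and Theorem \ref{thm:BG}.

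\subsection{Outline of the paper}

Section \ref{sec:model} contains the assumptions and the main results. Section \ref{sec:count} recalls the counting bound and derives the basic properties of the window entropy. Section \ref{sec:jump} introduces the Cauchy jump process and proves \eqref{eq:intro_pde}. The results at finite $N$ are proved in Section \ref{sec:finite}, and those on the microscopic limit in Section \ref{sec:micro}. Appendix \ref{app:stable} verifies the assumptions for the examples.

\section{Model and main theorems}\label{sec:model}

\subsection{Model}

Throughout, $H=H_N$ is a random $N\times N$ real symmetric or complex Hermitian matrix, with $N\ge2$. We write $\cau$ for a diagonal matrix of independent Cauchy variables with density $1/(\pi(1+r^2))$, independent of everything else.

\begin{assumption}\label{ass:density}
We have $H=B+V$, where $B$ is Hermitian, possibly random, and $V$ is diagonal and independent of $B$. The entries of $V$ are independent and have densities bounded by a constant $M$.
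\end{assumption}

The second assumption is used only for the microscopic limit. It says that noise of the size of the level spacing cannot be detected.

\begin{assumption}\label{ass:stable}
For each fixed $s\in\RR$, the total variation distances from the law of $H$ to the laws of $H+\frac sN\cau$ and of $H+\frac sN$ tend to zero as $N\to\infty$.
\end{assumption}

\begin{lemma}\label{lem:examples}
Both assumptions hold in the following cases, for arbitrary $B$.
\begin{enumerate}
\item $H=B+V$, and the $V_x$ have a common density $\nu$, independent of $N$, with $\nu>0$ almost everywhere and $\nu',\nu''\in L^1(\RR)$.
\item $H=B+V+\tau_N(\alpha_1\cau+\alpha_2)$, where $B+V$ satisfies Assumption \ref{ass:density}, the scalars $\alpha_1,\alpha_2$ are independent and uniform on $[0,1]$, and $N\tau_N\to\infty$ arbitrarily slowly.
\end{enumerate}
\end{lemma}

\subsection{Preliminary notation}

Write $z=E+\ii\eta$ with $\eta>0$, and $\Av_x=N^{-1}\sum_{x=1}^N$. The Poisson kernel is $P_z(\lambda)=\pi^{-1}\Im(\lambda-z)^{-1}$, and we abbreviate $P_\eta=P_{\ii\eta}$. For a probability vector $p$ let $\Ent(p)=-\sum p_j\log p_j$. The entropy of an eigenvector is
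\[
\Ent(u_j)=-\sum_x|u_j(x)|^2\log|u_j(x)|^2\in[0,\log N].
\]
The local and the empirical spectral densities at resolution $\eta$ are
\[
\rho_x(z)=\frac1\pi\Im G_{xx}(z)=\sum_j|u_j(x)|^2P_z(\lambda_j),
\qquad
\rho(z)=\Av_x\rho_x(z)=\frac1N\sum_jP_z(\lambda_j).
\]

\begin{definition}[Window entropy]
The weight of the site $x$ is distributed among the eigenvectors near $E$ according to the probability vector $p_{x,z}(j)=|u_j(x)|^2P_z(\lambda_j)/\rho_x(z)$. The \emph{window entropy} is
\[
\fh(z)=\Av_x\,\rho_x(z)\Ent(p_{x,z}).
\]
\end{definition}

The window contains about $N\eta$ eigenvalues. If a typical site sees about $(N\eta)^D$ of them, then $\EE\fh/\EE\rho\approx D\log(N\eta)$.

For complex random variables, $\Var X=\EE|X-\EE X|^2$. The letter $C$ denotes constants that do not depend on $N$.

\subsection{Statement of main results}

The first result is exact at every $N$.

\begin{theorem}[Entropy formula]\label{thm:exact}
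Let $A$ be any deterministic Hermitian matrix and let $H=A+\gamma\cau$ with $\gamma>0$. Define the spectral form factor by $K_\gamma(t)=N^{-1}\Var\tr e^{\ii tH}$. Then
\begin{equation}\label{eq:exact}
\frac1N\,\EE\sum_j\Ent(u_j)
=\lim_{\eta\downarrow0}\int_0^\infty e^{-2\eta t}\left(1-K_\gamma(t)-\frac{\partial_\gamma K_\gamma(t)}{2t}\right)\frac{dt}{t}.
\end{equation}
\end{theorem}

At a critical point $K_\gamma$ is expected to have a plateau of height $\chi$ for $1\ll t\ll N$, and to approach $1$ for $t\gg N$. The right side of \eqref{eq:exact} should then be about $(1-\chi)\log N$. The next theorem makes this precise, locally in energy. Define
\begin{equation}\label{eq:vU}
v(z)=2\pi N\eta\Var\rho(z),\qquad U(z)=\EE\Av_x\rho_x(z)\log\rho_x(z).
\end{equation}
Let $n(E)$ and $S(E)$ be the densities of the measures $N^{-1}\EE\sum_j\delta_{\lambda_j}$ and $N^{-1}\EE\sum_j\Ent(u_j)\delta_{\lambda_j}$. A Poisson process of intensity $Nn$ has $v=n$. Thus $v/n$ is the compressibility at scale $\eta$, and $S/n$ is the mean entropy of an eigenvector at energy $E$.

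\begin{theorem}[Bogomolny--Giraud relation]\label{thm:BG}
Let $A$ be Hermitian with independent, possibly deterministic, entries on and above the diagonal. Let $H=A+\gamma\cau$.
\begin{enumerate}
\item Suppose that the diagonal entries of $A$ have densities bounded by $M$. Fix a smooth probability density $\varphi$ supported in $[0,1]^2$. For $E_0\in\RR$ and $N^{-1/2}\le\delta\le1/2$, let $\avg{\cdot}$ denote the average over $(E,\gamma)=(E_0+\delta a,\delta+\delta b)$ with respect to $\varphi(a,b)\,da\,db$. Set
\[
D_N=\frac{\avg{S}}{\avg{n}\log N},\qquad
\chi_N=\frac1{\log N}\int_{1/N}^{\delta^2}\frac{\avg{v(E+\ii\eta)}}{\avg{n}}\,\frac{d\eta}{\eta}.
\]
Then, with $C$ depending only on $M$ and $\varphi$,
\begin{equation}\label{eq:BGfinite}
|\chi_N+D_N-1|\le\frac{C\log(1/\delta)}{\avg{n}\log N}.
\end{equation}
\item Fix $\gamma>0$. For every $E\in\RR$ and $N^{-1}\le\eta\le N^{-1/2}$, with $C$ depending only on $\gamma$,
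\begin{equation}\label{eq:BGfixed}
|v(z)+\eta\,\partial_\eta U(z)|\le C\sqrt N\,\eta\log N .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The error in \eqref{eq:BGfinite} vanishes when $\delta=N^{-o(1)}$ and $\avg n$ is bounded below. If the potential is Cauchy to begin with, the noise $\gamma\cau$ amounts to an average over the disorder strength. The second statement involves no averaging and so applies exactly at a mobility edge. In it, $-\eta\partial_\eta U/n$ is one minus the information dimension of the local spectral measure at scale $\eta$.
\end{remark}

We turn to the microscopic scale, where no Cauchy component is needed. Let $E=E_N$ be any sequence of energies and put
\[
\xi_j=N(\lambda_j-E),\qquad \Xi_N=\sum_j\delta_{\xi_j},\qquad
h_N(y)=\frac{\EE\fh(E+\ii y/N)}{\EE\rho(E+\ii y/N)} .
\]
Under Assumptions \ref{ass:density} and \ref{ass:stable} the point processes $\Xi_N$ are tight and all their limits are stationary. \emph{In the rest of this section we make both assumptions and work along a subsequence on which $\Xi_N$ converges in law to a process $\Xi$ of intensity $n>0$.} Let $I=\lim_{L\to\infty}\Xi([0,L])/L$ be its asymptotic density, which equals $n$ if $\Xi$ is ergodic. The compressibility at scale $y$ is
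\begin{equation}\label{eq:chi}
\chi(y)=\frac{2\pi y}{n}\,\EE\big(\Xi(P_y)-I\big)^2 .
\end{equation}

\begin{theorem}[Microscopic identity]\label{thm:micro}
For every $y>0$ we have $0\le\chi(y)\le1$ and
\begin{equation}\label{eq:micro}
h_N(y)\longrightarrow h(y):=\int_0^y\big(1-\chi(s)\big)\frac{ds}{s}.
\end{equation}
The function $h$ is concave. If $\EE(\Xi([0,L])-IL)^2/(nL)$ converges to a finite limit $\chi$ as $L\to\infty$, then $D=\lim_{y\to\infty}h(y)/\log y$ exists and $\chi+D=1$.
\end{theorem}

The two extreme cases of this identity describe the two phases. Recall that a mixed Poisson process is a homogeneous Poisson process with a possibly random intensity.

\begin{theorem}[Criterion for Poisson statistics]\label{thm:poisson}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Xi$ is a mixed Poisson process.
\item[(b)] $\chi(y)=1$ for some $y>0$.
\item[(c)] Neighboring eigenvectors do not overlap: for every $R>0$,
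\[
\EE\sum_{i\ne j:\ |\xi_i|,|\xi_j|\le R}\ \sum_x|u_i(x)u_j(x)|\longrightarrow0 .
\]
\end{enumerate}
If these conditions fail, then the levels repel. More precisely, the smoothed pair density $\EE\sum_{i\ne j}P_y(\xi_i)P_y(\xi_j)$ of $\Xi$ is nondecreasing in $y$, and for every $y$ it is strictly smaller than its mixed Poisson value $\EE I^2$.
\end{theorem}

\begin{corollary}[Delocalization implies rigidity]\label{cor:rigid}
Suppose that there is $\kappa<\infty$ such that for every $y\ge1$,
\begin{equation}\label{eq:deloc}
\limsup_N\ \EE\sum_jP_y(\xi_j)\big(\log N-\Ent(u_j)\big)\le n\kappa .
\end{equation}
Then $h(y)\ge\log(4\pi ny)-\kappa$ for $y\ge1$. Consequently $\int_1^\infty\chi(y)\,dy/y<\infty$ and $\chi(y)\to0$ as $y\to\infty$.
\end{corollary}

By Jensen's inequality $\log N-\Ent(u_j)\le\log(N\|u_j\|_4^4)$. Hence \eqref{eq:deloc} is weaker than the usual requirement that the inverse participation ratio $\|u_j\|_4^4$ be of order $1/N$ on average.

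\begin{remark}
The constants can be checked on the Gaussian unitary ensemble. The sine process with $n=1$ has $\chi(y)=(1-e^{-4\pi y})/(4\pi y)$. Formula \eqref{eq:micro} then gives $\log(4\pi y)-h(y)\to1-\gamma_{\mathrm{Euler}}$ as $y\to\infty$. This number equals $\EE|g|^2\log|g|^2$ for a standard complex Gaussian $g$. So the sine kernel predicts exactly the entropy of a Gaussian eigenvector.
\end{remark}

\section{Counting bounds and their consequences}\label{sec:count}

The following bound extends the estimates of Wegner and Minami. It is proved in \cite{CGK}, by spectral averaging and interlacing, for deterministic $B$. The general case follows by conditioning on $B$.

\begin{proposition}[\cite{CGK}]\label{prop:CGK}
Under Assumption \ref{ass:density}, let $J_1\subset\dots\subset J_k$ be bounded intervals. The expected number of ordered $k$-tuples of distinct indices with $\lambda_{j_a}\in J_a$ for all $a$ is at most $\prod_{a=1}^kMN|J_a|$.
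\end{proposition}

In particular $n(E)\le M$, $\EE\rho(z)\le M$, and the spectrum is almost surely simple. The number of points $\xi_j=N(\lambda_j-E)$ in a unit interval has bounded moments, uniformly in $E$. Minkowski's inequality therefore gives
\begin{equation}\label{eq:moments}
\big(\EE|\Xi_N(f)|^p\big)^{1/p}\le C_{p,M}\sum_{k\in\ZZ}\ \sup_{[k,k+1]}|f|,\qquad p\ge1 .
\end{equation}
It follows that $\Xi_N$ is tight. It also follows that if $\Xi_N\to\Xi$ in law, then all joint moments of $\Xi_N(f)$ converge, for continuous functions $f=O(|\xi|^{-3/2})$.

Let $\nabla$ and $\Delta$ act on the variables $(E,\eta)$. Define
\begin{equation}\label{eq:Theta}
\theta_x(z)=\frac{\eta|\nabla\rho_x|}{\rho_x}=\frac{\eta|G_{xx}'|}{\Im G_{xx}}
=\Big|\sum_jp_{x,z}(j)\frac{\lambda_j-\bar z}{\lambda_j-z}\Big|,
\qquad
\Theta(z)=\Av_x\rho_x\theta_x^2 .
\end{equation}
The last expression for $\theta_x$ shows that $0\le\Theta\le\rho$.

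\begin{lemma}[Window entropy]\label{lem:window}
For every Hermitian matrix,
\begin{gather}
\fh=\Av_x\rho_x\log\rho_x+\frac1N\sum_jP_z(\lambda_j)\Ent(u_j)-\frac1N\sum_jP_z(\lambda_j)\log P_z(\lambda_j),\label{eq:split}\\
\eta^2\Delta\big(\Av_x\rho_x\log\rho_x\big)=\Theta,\qquad
\eta^2\Delta\fh=\Theta-\rho,\qquad
\eta|\nabla\fh|\le\fh .\label{eq:laplace}
\end{gather}
Under Assumption \ref{ass:density}, for all $E\in\RR$ and $y>0$,
\begin{equation}\label{eq:hbound}
\EE\fh(E+\ii y/N)\le C_M\,y^{1/4},\qquad \EE\fh(E+\ii y/N)^2\le C_{M,y}.
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq:split} follows by expanding $\log p_{x,z}(j)$ and using $\sum_x|u_j(x)|^2=1$. A positive harmonic function $f$ satisfies $\Delta(f\log f)=|\nabla f|^2/f$. This gives the first identity in \eqref{eq:laplace}. It also gives the second, because $|\nabla P_z|=P_z/\eta$ and the middle term of \eqref{eq:split} is harmonic. With $b_j=|u_j(x)|^2P_z(\lambda_j)$ we have
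\[
\nabla\big(\rho_x\Ent(p_{x,z})\big)=-\sum_j\nabla b_j\,\log p_{x,z}(j),\qquad |\nabla b_j|=b_j/\eta,
\]
which proves the gradient bound.

For \eqref{eq:hbound}, write $P_j=P_y(\xi_j)$, so that $\rho=\sum_jP_j$. The mixture of the vectors $p_{x,z}$ with weights $\rho_x/(N\rho)$ is $(P_j/\rho)_j$. By the concavity of entropy and the bound $\log(1+u)\le4u^{1/4}$,
\[
\fh\le\sum_jP_j\log\frac{\rho}{P_j}\le4\sum_jP_j^{3/4}\Big(\sum_{k\ne j}P_k\Big)^{1/4}.
\]
The second moment bound follows from \eqref{eq:moments}. For the first moment, H\"older's inequality gives
\[
\EE\fh\le4\Big(\EE\sum_jP_j^{3/4}\Big)^{3/4}\Big(\EE\sum_{j\ne k}P_j^{3/4}P_k\Big)^{1/4}.
\]
The superlevel sets of $P_y$ are nested intervals. By Proposition \ref{prop:CGK}, the two expectations are therefore at most $M\int P_y^{3/4}$ and $M^2\int P_y^{3/4}$. Finally $\int P_y^{3/4}=Cy^{1/4}$.
\end{proof}

\section{Cauchy jump process}\label{sec:jump}

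Let $A$ be a random Hermitian matrix and let $H(\gamma)=A+\gamma\cau$. At each time $\gamma$ this matrix has the law obtained by letting the diagonal entries of $A$ perform independent Cauchy processes. Let $\Pi_x$ be the projection onto the coordinate $x$. The generator of the process is
\[
\gen F(H)=\sum_x\ \mathrm{p.v.}\!\int_\RR\big(F(H+r\Pi_x)-F(H)\big)\frac{dr}{\pi r^2}.
\]
That is, $\partial_\gamma\EE F(H(\gamma))=\EE\gen F(H(\gamma))$ whenever $F$ and its first two derivatives in the diagonal entries are bounded. All functions used below are of this kind.

The resolvent is bounded and holomorphic when the diagonal entries range over the lower half plane. The same holds for $e^{\ii tH}$, $t>0$, in the upper half plane. Poisson's formula thus gives Lloyd's identities: the averages over $\cau$ of $(A+\gamma\cau-z)^{-1}$ and $e^{\ii t(A+\gamma\cau)}$ are $(A-z-\ii\gamma)^{-1}$ and $e^{-\gamma t}e^{\ii tA}$. Differentiating at $\gamma=0$,
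\begin{equation}\label{eq:lloyd}
\gen G(z)=\partial_\eta G(z),\qquad\gen e^{\ii tH}=-te^{\ii tH}.
\end{equation}
Expanding the square in the definition of $\gen$ gives
\begin{equation}\label{eq:carre}
\gen|F|^2=2\Re\big(\bar F\,\gen F\big)+\sum_x\int_\RR|F(H+r\Pi_x)-F(H)|^2\frac{dr}{\pi r^2}.
\end{equation}

\begin{lemma}[Rank one jumps]\label{lem:rankone}
Let $\mathsf d_x(r)=\tr(H+r\Pi_x-z)^{-1}-\tr G(z)$. With $\sigma=-1/r$,
\begin{equation}\label{eq:rankone}
\mathsf d_x(r)=\frac{G_{xx}'(z)}{\sigma-G_{xx}(z)} .
\end{equation}
Moreover,
\begin{equation}\label{eq:qv}
\int_\RR|\mathsf d_x(r)|^2\frac{dr}{\pi r^2}
=2\int_\RR\big(\Im\mathsf d_x(r)\big)^2\frac{dr}{\pi r^2}
=\frac{\pi\rho_x\theta_x^2}{\eta^2}.
\end{equation}
\end{lemma}

\begin{proof}
Take the logarithmic derivative in $z$ of $\det(H+r\Pi_x-z)=(1+rG_{xx})\det(H-z)$ to get \eqref{eq:rankone}. The substitution $\sigma=-1/r$ turns $dr/r^2$ into $d\sigma$. For $\Im g>0$ we have $\int|\sigma-g|^{-2}d\sigma=\pi/\Im g$ and $\int(\sigma-g)^{-2}d\sigma=0$. By the first formula, the left side of \eqref{eq:qv} equals $|G_{xx}'|^2/\Im G_{xx}=\pi\rho_x\theta_x^2/\eta^2$. By the second, the real and imaginary parts of $\mathsf d_x$ contribute equally.
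\end{proof}

\begin{proposition}[Variance identity]\label{prop:variance}
For the matrix $H(\gamma)$,
\begin{equation}\label{eq:pde}
(\partial_\gamma-\partial_\eta)\,\EE\rho(z)^2=(\partial_\gamma-\partial_\eta)\Var\rho(z)=\frac{\EE\Theta(z)}{2\pi N\eta^2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply \eqref{eq:carre} to $F=\rho(z)=(\pi N)^{-1}\Im\tr G(z)$. By \eqref{eq:lloyd} the first term is $\partial_\eta(\rho^2)$. By \eqref{eq:qv} the second term is $(\pi N)^{-2}\sum_x\pi\rho_x\theta_x^2/(2\eta^2)=\Theta/(2\pi N\eta^2)$. Finally, $(\partial_\gamma-\partial_\eta)\EE\rho=0$ by \eqref{eq:lloyd}.
\end{proof}

\section{Proof of the results at finite $N$}\label{sec:finite}

\subsection{The entropy formula}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We first prove a deterministic identity. Fix $H$ with simple spectrum and fix a site $x$. Define
\[
\mathsf s_x(\eta)=-\int_\RR\rho_x\log\rho_x\,dE-\log(4\pi\eta).
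\]
Choose an index $j$ with probability $|u_j(x)|^2$ and add to $\lambda_j$ an independent Cauchy variable of width $\eta$. The sum has density $\rho_x(\cdot+\ii\eta)$, and the Cauchy law has differential entropy $\log(4\pi\eta)$. So $\mathsf s_x(\eta)$ is the mutual information between $j$ and the sum. In particular,
\begin{equation}\label{eq:mutual}
0\le\mathsf s_x\le\log N,\qquad
\mathsf s_x(\infty)=0,\qquad
\mathsf s_x(0+)=-\sum_j|u_j(x)|^2\log|u_j(x)|^2 .
\end{equation}
Since $\Delta(\rho_x\log\rho_x)=\rho_x\theta_x^2/\eta^2$ and the term $\partial_E^2$ integrates to zero,
\begin{equation}\label{eq:s2}
\mathsf s_x''(\eta)=\frac1{\eta^2}-\frac1{\eta^2}\int_\RR\rho_x\theta_x^2\,dE .
\end{equation}

For $t>0$ define
\[
T(t,r)=\tr e^{\ii t(H+r\Pi_x)}-\tr e^{\ii tH},\qquad
q_x(t)=\int_\RR|T(t,r)|^2\frac{dr}{\pi r^2}.
\]
We have $\mathsf d_x(r)=\ii\int_0^\infty e^{\ii zt}\,\overline{T(t,r)}\,dt$. Integrate \eqref{eq:qv} over $E$ and apply Plancherel's theorem to obtain
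\begin{equation}\label{eq:plancherel}
\frac1{\eta^2}\int_\RR\rho_x\theta_x^2\,dE=2\int_0^\infty e^{-2\eta t}q_x(t)\,dt .
\end{equation}

We need the behavior of $q_x$ at small $t$. When $H=0$, the function $T$ equals $T_0=e^{\ii tr}-1$ and $q_x=2t$. In general $\partial_rT=\ii t\,(e^{\ii t(H+r\Pi_x)})_{xx}$, so $|T|$ and $|T_0|$ are at most $\min(t|r|,2N)$. Since $\|e^{\ii t(H+r\Pi_x)}-e^{\ii tr\Pi_x}\|\le t\|H\|$, we also have $|T-T_0|\le t\|H\|\min(t|r|,2N)$. Integration in $r$ gives
\begin{equation}\label{eq:smallt}
\Big|1-\frac{q_x(t)}{2t}\Big|\le CN\min(1,t\|H\|).
\end{equation}
We claim that
\begin{equation}\label{eq:pathwise}
\mathsf s_x(\eta)=\int_0^\infty e^{-2\eta t}\Big(1-\frac{q_x(t)}{2t}\Big)\frac{dt}{t}.
\end{equation}
By \eqref{eq:smallt} the integral converges absolutely and tends to zero as $\eta\to\infty$. By \eqref{eq:s2} and \eqref{eq:plancherel} the two sides have the same second derivative. Their difference is affine in $\eta$ and vanishes at infinity, so it is zero.

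Now let $H=A+\gamma\cau$. Apply \eqref{eq:lloyd} and \eqref{eq:carre} to $F=\tr e^{\ii tH}$. Since $\partial_\gamma|\EE F|^2=-2t|\EE F|^2$, we get
\[
\partial_\gamma K_\gamma(t)+2tK_\gamma(t)=\EE\Av_xq_x(t).
\]
Average \eqref{eq:pathwise} over $x$ and take expectations. Fubini's theorem applies by \eqref{eq:smallt}, because $\EE\log(1+\|H\|)<\infty$. Letting $\eta\downarrow0$ and using \eqref{eq:mutual} with bounded convergence proves \eqref{eq:exact}.
\end{proof}

\subsection{The Bogomolny--Giraud relation}

\begin{proof}[Proof of Theorem \ref{thm:BG}]
Write $W(\eta,\gamma)=2\pi N\Var\rho(E+\ii\eta)=v/\eta$ and $\ell(\eta)=\log(1/\eta)$. By \eqref{eq:laplace} and \eqref{eq:pde},
\begin{equation}\label{eq:WU}
(\partial_\gamma-\partial_\eta)W=\frac{\EE\Theta}{\eta^2}=\Delta U .
\end{equation}

We begin with a priori bounds. Resampling the entries $(A_{xy})_{y\ge x}$ for one $x$ is a perturbation of rank at most two. By interlacing, it changes $\tr(A-z)^{-1}$ by at most $C/\eta$. The Efron--Stein inequality then gives $W(\eta,0)\le C/\eta^2$. Along the segment from $(\eta+\gamma,0)$ to $(\eta,\gamma)$ we have $\EE\Theta\le\EE\rho\le C$. This follows from Proposition \ref{prop:CGK} in part 1 and from Lloyd's identity in part 2. Integrating \eqref{eq:WU} along this segment gives
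\begin{equation}\label{eq:Wbound}
0\le W(\eta,\gamma)\le C\gamma^{-2}+C\eta^{-1}.
\end{equation}
Since $\rho_x\le1/(\pi\eta)$ and $|\partial_\eta\rho_x|\le\rho_x/\eta$, we also have
\begin{equation}\label{eq:Ubound}
|U|+\eta|\partial_\eta U|\le C\ell(\eta)\qquad\text{for }\eta\le3/4 .
\end{equation}

\emph{Part 1.} Let $\eta\le\delta^2$. On the support of the average we have $\gamma\ge\delta$, so $W\le C/\eta$. Put $Q(\eta)=\partial_\eta\avg U+\avg W$. By \eqref{eq:WU}, $Q'=\avg{\partial_\gamma W}-\avg{\partial_E^2U}$. Moving the derivatives onto $\varphi$ and using \eqref{eq:Wbound} and \eqref{eq:Ubound}, we find
\[
|Q'(\eta)|\le\frac{C}{\delta\eta}+\frac{C\ell(\eta)}{\delta^2},\qquad
|Q(\delta^2)|\le\frac{C\ell(\delta)}{\delta^2}.
\]
Hence $\int_0^{\delta^2}|Q|\,d\eta\le C\ell(\delta)$. Together with $|\avg U(\delta^2)|\le C\ell(\delta)$, this gives
\begin{equation}\label{eq:Usum}
\avg U(1/N)=\int_{1/N}^{\delta^2}\avg W\,d\eta+O(\ell(\delta))=\chi_N\avg n\log N+O(\ell(\delta)).
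\end{equation}

Next take the expectation of \eqref{eq:split} at $\eta=1/N$. The left side is $O(1)$ by \eqref{eq:hbound}. Write $P_\eta\log P_\eta=P_\eta\log N+P_\eta\log(\eta P_\eta)$. The last function has bounded $L^1$ norm, and $n\le M$. Therefore
\[
U+P_\eta*S-(P_\eta*n)\log N=O(1).
\]
Convolution with $P_\eta$ changes the averaging density in $E$ by $O(\eta/\delta)$ in $L^1$; see \eqref{eq:seconddiff} below. Since $S\le M\log N$ and $\eta/\delta\le N^{-1/2}$, we obtain
\[
\avg U(1/N)+\avg S=\avg n\log N+O(1).
\]
Combined with \eqref{eq:Usum}, this is \eqref{eq:BGfinite}.

\emph{Part 2.} Put $\eta_1=N^{-1/2}$. We may assume $\eta_1\le\gamma/2$, since \eqref{eq:Wbound} and \eqref{eq:Ubound} cover bounded $N$. For $\gamma'\in[\gamma/2,\gamma]$, regard $\gamma'$ and $E$ as the scale and the location of the $N$ Cauchy variables in $A+\gamma'\cau-E$. The logarithmic derivative of their joint density in either parameter is a sum of $N$ independent, centered, bounded variables. The second logarithmic derivative is $O(N)$. By the Cauchy--Schwarz inequality, every bounded function $F$ of $A+\gamma'\cau-E$ satisfies
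\[
|\partial_{\gamma'}\EE F|\le C\sqrt N\,(\EE F^2)^{1/2},\qquad|\partial_E^2\EE F|\le CN\,(\EE F^2)^{1/2}.
\]
For $\tau\in[N^{-1},\eta_1]$ we have $\EE\rho(E+\ii\tau)^2\le C$ by \eqref{eq:moments}. So at the point $E+\ii\tau$ we get $|\partial_{\gamma'}\EE\Theta|\le C\sqrt N$ and $|\partial_E^2U|\le CN\log N$. Integrating \eqref{eq:WU},
\begin{align*}
W(\eta,\gamma)&=W(\eta_1,\gamma+\eta-\eta_1)+\int_\eta^{\eta_1}\EE\Theta(\tau,\gamma+\eta-\tau)\frac{d\tau}{\tau^2}\\
&=\int_\eta^{\eta_1}\Delta U(\tau,\gamma)\,d\tau+O(\sqrt N\log N)
=-\partial_\eta U(\eta,\gamma)+O(\sqrt N\log N).
\end{align*}
The boundary terms at $\eta_1$ were bounded by \eqref{eq:Wbound} and \eqref{eq:Ubound}. Multiplying by $\eta$ gives \eqref{eq:BGfixed}.
\end{proof}

\section{Proof of the results on the microscopic scale}\label{sec:micro}

In this section $z=E+w/N$ with $w=a+\ii y$, and we regard $\rho$, $\fh$ and $\Theta$ as functions of $w$. Thus $\rho(w)=\Xi_N(P_w)$ and $\eta^2\Delta_z=y^2\Delta_w$. Put $H_s=H+\frac sN\cau$. This matrix and $H+\frac sN$ both satisfy Assumption \ref{ass:density} with the same $M$.

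Assumption \ref{ass:stable} is used in the following form. Suppose that $F_N$ has bounded second moments under the laws of $H$, $H_s$ and $H+\frac sN$. Then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:transfer}
\EE F_N(H_s)-\EE F_N(H)\to0,\qquad \EE F_N(H+\tfrac sN)-\EE F_N(H)\to0 .
\end{equation}
The second statement shows that $\Xi$ is stationary. By the mean ergodic theorem, $\Xi(P_{a+\ii y})\to I$ in every $L^p$ with $p<\infty$ as $y\to\infty$. Moreover, $I$ is the conditional expectation of $\Xi(P_w)$ given the translation invariant events. So, with $m(y)=\EE\,\Xi(P_y)^2$,
\begin{equation}\label{eq:m}
m(y)-\EE I^2=\frac{n\chi(y)}{2\pi y},\qquad m(\infty)=\EE I^2 .
\end{equation}
Let $R_2$ be the reduced second factorial moment measure of $\Xi$, which is uniformly bounded on unit intervals by \eqref{eq:moments}. Then
\begin{equation}\label{eq:pair}
m(y)-\frac{n}{2\pi y}=\EE\sum_{i\ne j}P_y(\xi_i)P_y(\xi_j)=\int P_{2y}\,dR_2 .
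\end{equation}
In particular $m$ and $\chi$ are real analytic.

\subsection{The microscopic identity}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
Fix $a\in\RR$ and $0<y_0<y_1$. Integrating \eqref{eq:pde} gives
\[
\EE\rho(a+\ii y_0;H_{y_1-y_0})^2-\EE\rho(a+\ii y_1;H)^2
=\frac1{2\pi}\int_{y_0}^{y_1}\EE\Theta(a+\ii y;H_{y_1-y})\frac{dy}{y^2}.
\]
Since $0\le\Theta\le\rho$, the bounds \eqref{eq:moments} and \eqref{eq:transfer} let us replace every $H_s$ by $H$ with an error $o(1)$. Hence
\[
\int_{y_0}^{y_1}\EE\Theta(a+\ii y)\frac{dy}{y^2}\longrightarrow2\pi\big(m(y_0)-m(y_1)\big).
\]
The functions $\EE\Theta$ are bounded by $M$, so $y^{-2}\EE\Theta\to-2\pi m'(y)$ as distributions on the upper half plane. Because $\EE\rho(w)\to n$, we also get
\begin{equation}\label{eq:mprime}
0\le-2\pi m'(y)\le n/y^2 .
\end{equation}
Integrating from $y$ to infinity and using \eqref{eq:m} shows that $0\le\chi(y)\le1$.

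By \eqref{eq:laplace} and \eqref{eq:hbound}, the functions $w\mapsto\EE\fh(w)$ are locally bounded and equicontinuous. Let $u$ be any locally uniform subsequential limit. By \eqref{eq:hbound} and \eqref{eq:transfer}, $u$ depends only on $y$. Passing to the limit in $y^2\Delta\EE\fh=\EE\Theta-\EE\rho$ gives
\[
u''(y)=-2\pi m'(y)-\frac n{y^2},
\]
which is nonpositive by \eqref{eq:mprime}. By \eqref{eq:m}, there is a constant $c$ such that
\[
u'(y)=\frac{n(1-\chi(y))}{y}+c .
\]
Now use the bound $0\le u(y)\le Cy^{1/4}$ from \eqref{eq:hbound}. At infinity it forces $c=0$, and at zero it forces $u(0+)=0$. Therefore $u=nh$. The limit does not depend on the subsequence, which proves \eqref{eq:micro} and the concavity of $h$.

For the last statement, let $\Sigma(L)=\EE(\Xi([0,L])-IL)^2$. Integrating by parts against the counting function of $\Xi-I\,d\xi$, and using $\int P_y'=0$, we get
\[
\EE\big(\Xi(P_y)-I\big)^2=-\frac12\iint P_y'(a)P_y'(b)\,\Sigma(|a-b|)\,da\,db
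=\frac12\int P_{2y}''(a)\,\Sigma(|a|)\,da .
\]
If $\Sigma(L)/(nL)\to\chi$, then $\Sigma(L)\le CL$ for all $L>0$. Rescale $a$ by $y$ and apply dominated convergence. Since $\int P_{2y}''(a)|a|\,da=1/(\pi y)$, we obtain $\chi(y)\to\chi$. Hence $h(y)/\log y\to1-\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
In the present variables, \eqref{eq:split} reads
\[
\fh(\ii y)=\Av_x\rho_x\log\rho_x-\sum_jP_y(\xi_j)\big(\log N-\Ent(u_j)\big)-\Xi_N(P_y\log P_y).
\]
By Jensen's inequality the expectation of the first term is at least $\EE\rho\,\log\EE\rho\to n\log n$. Also $\EE\,\Xi_N(P_y\log P_y)\to-n\log(4\pi y)$. Thus $h(y)\ge\log(4\pi ny)-\kappa$. By \eqref{eq:micro},
\[
\int_1^y\chi(s)\frac{ds}s=\log y-h(y)+h(1)\le\kappa+h(1)-\log(4\pi n).
\]
By \eqref{eq:m} and \eqref{eq:mprime}, $\chi(s)/s$ is nonincreasing. So $\chi(y)\le2\int_{y/2}^y\chi(s)\,ds/s$, which tends to zero.
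\end{proof}

\subsection{Poisson statistics}

By \eqref{eq:Theta}, the defect $\rho-\Theta$ is small exactly when a typical site gives nearly all of its weight in the window to one energy. A jump at such a site moves one eigenvalue and leaves the others in place. The Cauchy jump process then acts on the eigenvalues as a system of independent particles. The next lemma makes this precise.

\begin{lemma}\label{lem:independent}
If $\EE[\rho(\ii)-\Theta(\ii)]\to0$, then $\Xi$ is a mixed Poisson process.
\end{lemma}

\begin{proof}
Let $\alg$ be the algebra of real rational functions that have no real poles and are $O(\xi^{-2})$ at infinity. It contains the kernels $P_w$. Define
\[
\Lambda f(\xi)=\mathrm{p.v.}\!\int\big(f(\xi+r)-f(\xi)\big)\frac{dr}{\pi r^2}.
\]
Then $\Lambda P_w=\partial_yP_w$. Partial fractions and \eqref{eq:lloyd} show that $\Lambda$ preserves $\alg$ and that $N^{-1}\gen\,\Xi_N(f)=\Xi_N(\Lambda f)$ for $f\in\alg$.

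\emph{Step 1: the generator on products.} Let $g$ be a holomorphic self-map of the upper half plane and let $\sigma\in\RR$. For $f(\xi)=(\xi-w)^{-1}$ with $\Im w>0$, define
\[
d_f(g,\sigma)=\frac{g'(w)}{\sigma-g(w)}.
\]
Extend this definition to $f\in\alg$ by linearity, complex conjugation and differentiation in $w$. Put $g_x(w)=G_{xx}(E+w/N)$. By \eqref{eq:rankone}, a jump of size $r=-1/\sigma$ at the site $x$ changes $\Xi_N(f)$ by $d_f(g_x,\sigma)$. Hence, for $F=\prod_{b=1}^k\Xi_N(f_b)$ with $f_b\in\alg$,
\begin{equation}\label{eq:product}
\frac1N\gen F=\sum_{b}\Xi_N(\Lambda f_b)\prod_{c\ne b}\Xi_N(f_c)
+\sum_{|\mathsf S|\ge2}\Av_xJ_{\mathsf S}(g_x)\prod_{c\notin\mathsf S}\Xi_N(f_c).
\end{equation}
Here $\mathsf S$ runs over subsets of $\{1,\dots,k\}$ and
\[
J_{\mathsf S}(g)=\frac1\pi\int_\RR\prod_{b\in\mathsf S}d_{f_b}(g,\sigma)\,d\sigma .
\]
A change of variables gives $J_{\mathsf S}(\alpha g+\beta)=\alpha J_{\mathsf S}(g)$ for $\alpha>0$ and $\beta\in\RR$. For $g(w)=(\xi-w)^{-1}$ we have $d_f(g,-1/r)=f(\xi+r)-f(\xi)$, so $J_{\mathsf S}(g)$ equals
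\[
k_{\mathsf S}(\xi):=\int_\RR\prod_{b\in\mathsf S}\big(f_b(\xi+r)-f_b(\xi)\big)\frac{dr}{\pi r^2}.
\]

\emph{Step 2: linearization.} The maps $g$ with $g(\ii)=\ii$ are exactly
\[
g_p(w)=\int\frac{1+\xi w}{\xi-w}\,p(d\xi),
\]
where $p$ ranges over the probability measures on the circle $\RR\cup\{\infty\}$. These measures form a weakly compact set, and $g_p$ depends continuously on $p$ in the topology of locally uniform convergence. In particular $|d_f(g_p,\sigma)|\le C_f/(1+|\sigma|)$ uniformly in $p$. Since $|\mathsf S|\ge2$, the map $p\mapsto J_{\mathsf S}(g_p)$ is continuous. At a point mass it equals $(1+\xi^2)k_{\mathsf S}(\xi)$, so $k_{\mathsf S}$ is continuous and $O(\xi^{-2})$.

The continuous function $1-|\int\frac{\xi+\ii}{\xi-\ii}\,p(d\xi)|^2$ vanishes only at point masses. By compactness, for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
\Big|J_{\mathsf S}(g_p)-\int J_{\mathsf S}(g_{\delta_\xi})\,p(d\xi)\Big|
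\le\varepsilon+C_\varepsilon\Big(1-\Big|\int\frac{\xi+\ii}{\xi-\ii}\,p(d\xi)\Big|^2\Big).
\]
Up to a real additive constant, $g_x=\pi\rho_x(\ii)\,g_p$ with $p=\sum_jp_{x,z}(j)\delta_{\xi_j}$ and $z=E+\ii/N$. Multiply the last bound by $\pi\rho_x(\ii)$ and average over $x$. Using \eqref{eq:Theta} and $\sum_x|u_j(x)|^2=1$, we obtain
\begin{equation}\label{eq:linear}
\big|\Av_xJ_{\mathsf S}(g_x)-\Xi_N(k_{\mathsf S})\big|\le\pi\varepsilon\rho(\ii)+\pi C_\varepsilon\big(\rho(\ii)-\Theta(\ii)\big).
\end{equation}
We have $0\le\rho-\Theta\le\rho$, and $\rho(\ii)$ has bounded moments of all orders. So the hypothesis implies that the left side of \eqref{eq:linear} tends to zero in $L^2$.

\emph{Step 3: invariance.} By Step 2, $|\Av_xJ_{\mathsf S}(g_x)|\le C\rho(\ii)$. Thus $F$ and $N^{-1}\gen F$ have bounded second moments. Apply \eqref{eq:transfer} to both sides of
\[
\EE F(H_1)-\EE F(H)=\int_0^1\EE\,N^{-1}\gen F(H_s)\,ds .
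\]
This gives $\EE\,N^{-1}\gen F(H)\to0$. By \eqref{eq:linear} we may replace $\Av_xJ_{\mathsf S}(g_x)$ by $\Xi_N(k_{\mathsf S})$ in \eqref{eq:product}. The result is $\gen_0F$, where $\gen_0$ is the sum of the operators $\Lambda$ acting on the individual points. Passing to the limit, $\EE\,\gen_0F(\Xi)=0$ for every polynomial $F$ in the statistics $\Xi(f)$, $f\in\alg$.

\emph{Step 4: identification.} Define
\[
Z(f_1,\dots,f_k)=\sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_bf_b(\xi_{j_b}),
\]
where the $\xi_j$ are now the points of $\Xi$. Since $\alg$ is an algebra, inclusion--exclusion expresses $Z$ as such a polynomial. Moreover $\gen_0Z=\sum_bZ(f_1,\dots,\Lambda f_b,\dots,f_k)$. By Step 3, the function
\[
s\mapsto\EE\,Z(P_{w_1+\ii s},\dots,P_{w_k+\ii s})
\]
is constant. As $s\to\infty$, terms with coinciding indices contribute $O(1/s)$, so the limit is $\EE I^k$. Hence the $k$-th factorial moment measure of $\Xi$ has constant Poisson integral $\EE I^k$. It is therefore $\EE I^k$ times Lebesgue measure. These are the factorial moment measures of a mixed Poisson process. They determine the law of $\Xi$, because $\EE I^k\le M^k$ by Proposition \ref{prop:CGK}.
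\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
All quantities are evaluated at $w=\ii$. Write $P_j=P_1(\xi_j)$, $p_x=p_{x,z}$ and $O_{ij}=\sum_x|u_i(x)u_j(x)|\le1$. Define
\[
\mathcal O=\Av_x\,\rho_x\sum_{i\ne j}p_x(i)p_x(j).
\]
For a probability vector $p$ and complex numbers $\omega_j$ of modulus one,
\[
1-\Big|\sum_jp_j\omega_j\Big|^2\le2\sum_{i\ne j}p_ip_j\le2\Ent(p).
\]
Therefore
\begin{equation}\label{eq:chain}
\rho-\Theta\le2\,\mathcal O\le2\,\fh .
\end{equation}

(a) implies (b). Given $I$, the variance of $\Xi(P_y)$ is $I\int P_y^2=I/(2\pi y)$. So $\chi\equiv1$.

(b) implies (c). The derivative $h'(y)=(1-\chi(y))/y$ is nonnegative and nonincreasing. If it vanishes at one point, it vanishes on a half line, and by analyticity everywhere. Thus $h\equiv0$, and $\EE\mathcal O\to0$ by Theorem \ref{thm:micro} and \eqref{eq:chain}. Since $\rho_xp_x(j)=N|u_j(x)|^2P_j$, we have
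\begin{equation}\label{eq:overlap}
\sqrt{P_iP_j}\;O_{ij}=\Av_x\,\rho_x\sqrt{p_x(i)p_x(j)} .
\end{equation}
The Cauchy--Schwarz inequality gives $\sum_{i\ne j}P_iP_jO_{ij}^2\le\rho\,\mathcal O$, which tends to zero in probability. The number of points in $[-R,R]$ has bounded moments, and $P_j\ge c_R>0$ there. This proves (c).

(c) implies (a). For pairs inside $[-R,R]$, use $p_x(i)p_x(j)\le\sqrt{p_x(i)p_x(j)}$ and \eqref{eq:overlap}. The remaining pairs contain a point outside $[-R,R]$. This gives
\[
\mathcal O\le\sum_{i\ne j:\ |\xi_i|,|\xi_j|\le R}O_{ij}+2\sum_{|\xi_j|>R}P_j .
\]
The last sum has expectation at most $M/R$. Letting $N\to\infty$ and then $R\to\infty$ gives $\EE\mathcal O\to0$. Now apply \eqref{eq:chain} and Lemma \ref{lem:independent}.

Finally, \eqref{eq:m} and \eqref{eq:pair} show that the smoothed pair density equals $\EE I^2-nh'(y)/(2\pi)$. It is nondecreasing because $h$ is concave. If (b) fails, then $h'(y)>0$ for every $y$.
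\end{proof}

\appendix

\section{Verification of the stability assumption}\label{app:stable}

\begin{proof}[Proof of Lemma \ref{lem:examples}]
In the first case $\nu$ is bounded by $\|\nu'\|_1$, so Assumption \ref{ass:density} holds. For $\eta>0$ let $\nu_\eta$ be one of $P_\eta*\nu$, $\nu(\cdot-\eta)$ and $\nu(\cdot+\eta)$. We claim that $(\nu_\eta-\nu)/\eta$ converges in $L^1$ as $\eta\to0$. For the translations this holds because $\nu'\in L^1$. For the convolution, write
\begin{equation}\label{eq:seconddiff}
\frac{P_\eta*\nu-\nu}{\eta}=\int_0^\infty\frac{\nu(\cdot+r)+\nu(\cdot-r)-2\nu}{\pi(r^2+\eta^2)}\,dr .
\end{equation}
The numerator has $L^1$ norm at most $\min(4,r^2\|\nu''\|_1)$, so dominated convergence applies.

The squared Hellinger distance between $\nu_\eta$ and $\nu$ is
\[
\int(\sqrt{\nu_\eta}-\sqrt\nu)^2=\eta\int\frac{|\nu_\eta-\nu|}{\eta}\cdot\frac{|\sqrt{\nu_\eta}-\sqrt\nu|}{\sqrt{\nu_\eta}+\sqrt\nu}.
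\]
The first factor in the integrand converges in $L^1$. The second is at most one, and it tends to zero almost everywhere because $\nu$ is continuous and positive almost everywhere. So the squared distance is $o(\eta)$. Squared Hellinger distance is subadditive over products. For $\eta=|s|/N$, the distance between the $N$-fold product measures therefore tends to zero, and so does the total variation distance. Adding the independent matrix $B$ cannot increase it.

In the second case, Assumption \ref{ass:density} holds after absorbing the extra terms into $B$. Widths of independent Cauchy variables add. Adding an independent copy of $\frac sN\cau$ thus has the same effect on the law as replacing $\alpha_1$ by $\alpha_1+|s|/(N\tau_N)$. Adding $s/N$ replaces $\alpha_2$ by $\alpha_2+s/(N\tau_N)$. In both cases the total variation distance is at most $|s|/(N\tau_N)\to0$.
\end{proof}

\end{document}
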